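\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[square]{natbib}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\sG}{\mathsf G}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sq}{\mathsf q}
\newcommand{\one}{\mathbf 1}
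\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{Step #1.}}
\DeclareMathOperator{\Var}{Var}

\title{The diffusive limit of the critical divisible sandpile in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Start the divisible sandpile on $\Z^4$ from i.i.d.\ masses of mean one. Bou-Rabee and Panagiotis proved that the mean odometer is of order $\log t$ and that its fluctuations are tight at diffusive times. They asked for the scaling limit when the masses are Gaussian. We prove that the limit exists and is not Gaussian: it solves a heat equation with spatial white noise and a critical Liouville nonlinearity, started from $-\infty$. The same limit holds for every law with an exponential moment whose lower tail decays faster than an explicit exponential, including Poisson masses. For these laws the normalized mean odometer is $\log t-\frac34\log\log t+C+o(1)$. The exponential rate is optimal, since for any smaller rate the coefficient of $\log t$ changes.
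\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

In the \textbf{divisible sandpile} of \citet{LP}, each site $x$ of the lattice starts with a mass $\sigma(x)$. In each round, every site holding more than one unit divides its surplus evenly among its neighbors. This paper concerns the lattice $\Z^4$. Call $\zeta\coloneqq(\sigma-1)/8$ the \textbf{scenery}, and let $P$ be the transition operator of simple random walk. The \textbf{odometer} $u_t(x)$, the amount passed from $x$ along each edge in $t$ rounds, obeys
\begin{equation}\label{eq:rec}
u_0=0,\qquad u_{t+1}=(\zeta+Pu_t)_+\,.
\end{equation}

For i.i.d.\ masses with mean one and finite positive variance, $u_t$ increases to infinity \citep{LMPU}. \citet[Theorem~1.3]{BP} quantified this growth. They found the diffusive scaling limit in dimensions at most three and, under tail assumptions, in dimensions at least five. In dimension four they proved that $\E u_t(0)\asymp\log t$, that the centered odometer is tight at diffusive times, and that it converges modulo constants to the membrane model at superdiffusive times. Their Problem~1.5 asks for the existence and identification of the diffusive limit for Gaussian scenery. We solve this problem and show that the answer is universal.

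\subsection{Main results}

Throughout, the scenery is i.i.d.\ and satisfies
\begin{equation}\label{eq:hyp}
\E\zeta(0)=0,\qquad \nu^2\coloneqq\Var\zeta(0)=\frac{\pi^2}8,\qquad \E e^{\theta_0|\zeta(0)|}<\infty\ \text{ for some }\theta_0>0\,.
\end{equation}
The value of $\nu$ is only a normalization, because \eqref{eq:rec} is positively homogeneous. Let $G$ be the Green function of the walk, and set
\[
\theta_*\coloneqq\sup\{\theta:\E e^{-\theta\zeta(0)}<\infty\}\in(0,\infty]\,.
\]
Let $\cW$ be white noise on $\R^4$ with $\Var\cW(\varphi)=\nu^2\int\varphi^2$. The limit is the solution of
\begin{equation}\label{eq:liouville}
\partial_Th=\tfrac18\Delta h+\cW+{:}e^{-2h}{:}\quad\text{on }(0,\infty)\times\R^4,\qquad h_0=-\infty\,.
\end{equation}
The exponential is renormalized by a derivative martingale, as in critical Gaussian multiplicative chaos. Subsection~\ref{ssec:liouville} gives the definition. For a function $v$ on $\Z^4$, write $v^{(R)}(z)\coloneqq v(\lfloor Rz\rfloor)$.

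\begin{theorem}[Diffusive limit in dimension four]\label{thm:main}
Equation \eqref{eq:liouville} has a unique solution $(h_T)_{T>0}$. If $\theta_*>2G(0)$, then the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is $c_*\in\R$, depending on the law of $\zeta(0)$, such that for all $T>0$ and $s>0$, as $R\to\infty$,
\[
\bigl(u_{\lfloor TR^2\rfloor}-2\log R+\tfrac34\log\log R-c_*\bigr)^{(R)}\Longrightarrow h_T\qquad\text{in }H^{-s}_{\rm loc}(\R^4)\,.
\]
Moreover, $\bigl(u_{\lfloor TR^2\rfloor}-\E u_{\lfloor TR^2\rfloor}(0)\bigr)^{(R)}\Longrightarrow h_T-\E h_T$ in the same space.
\item There is $C_*\in\R$ such that, as $t\to\infty$,
\[
\E u_t(0)=\log t-\tfrac34\log\log t+C_*+o(1)\,.
\]
\item The limit is not Gaussian. If $\varphi\in C_c^\infty(\R^4)$ is a probability density, then $h_T(\varphi)$ is unbounded above, and $\P(h_T(\varphi)\leq-x)\leq C\exp\{-ce^{2x}\}$ for all $x\geq0$.
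\end{enumerate}
\end{theorem}

Gaussian scenery has $\theta_*=\infty$, and so does every scenery that is bounded below. For a general variance $\nu^2$, the odometer is multiplied by $\sqrt8\,\nu/\pi$, and the hypothesis reads $\theta_*>\pi G(0)/(\sqrt2\,\nu)$. For example, $\mathrm{Pois}(1)$ masses give
\[
\E u_t(0)=\frac{1}{\sqrt8\,\pi}\bigl(\log t-\tfrac34\log\log t\bigr)+C+o(1)\,.
\]
The second result shows that the threshold $2G(0)$ cannot be lowered.

\begin{theorem}[Heavier exponential tails]\label{thm:heavy}
If $\gamma\coloneqq\theta_*/G(0)<2$, then
\[
\limsup_{t\to\infty}\frac{\E u_t(0)}{\log t}=\frac1\gamma+\frac\gamma4>1\,.
\]
The upper limit is a limit if $s^{-1}\log\P(\zeta(0)\leq-s)$ converges as $s\to\infty$.
\end{theorem}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:limit}, and Theorem~\ref{thm:heavy} in Section~\ref{sec:heavy}.

\subsection{Overview of the proofs}

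After adding a log-correlated linear field to $u_t$, the recursion \eqref{eq:rec} becomes a discrete gradient flow for the Dirichlet energy above a random obstacle $Y$. A walk run for $R^2$ steps meets about $R^2$ sites. The relevant height of the field is therefore that of the maximum of a \emph{two}-dimensional log-correlated field, $2\log R-\frac34\log\log R$.

We prove that the constrained energy $\Gamma$-converges to the Dirichlet energy plus an exponential term. All fields are stationary, so each energy is an expectation at a single site. We decompose $Y$ into scales and call a site good if its partial sums stay below a linear barrier. Three estimates are needed.
\begin{itemize}
\item The obstacle at bad sites is dominated by an explicit function of small energy (Lemma~\ref{lem:cover}).
\item Good peaks at intermediate distances have small interaction energy (Lemma~\ref{lem:two}).
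\item The shape of a good peak is asymptotically independent of the macroscopic field (Proposition~\ref{prop:one}).
\end{itemize}
The reflection at a site can only decrease when more of the obstacle is taken into account. This monotonicity lets the same local quantity bound the energy from both sides (Section~\ref{sec:hom}). The law of the scenery survives only in one constant, which is absorbed in $c_*$. Compactness and a comparison principle then give convergence of the flows.

\subsection{Open questions}

Our results do not describe the fluctuations at or below the threshold.

\begin{problem}
Find the diffusive limit when $\P(\zeta(0)\leq-s)\sim e^{-\theta_*s}$ and $\theta_*\leq2G(0)$. When $\gamma<2$, is it given by \eqref{eq:liouville} with the subcritical exponential ${:}e^{-\gamma h}{:}$?
\end{problem}

\subsection{Related work}

\subsubsection{Divisible sandpiles}
The closest earlier work is \citet{BP}, whose tightness theorem and concentration inequality we use. Those authors also suggested that multiplicative chaos might be relevant to their problem. The optimal-stopping representation comes from \citet{BPSH}. On the torus the final odometer solves a linear equation, and its scaling limit modulo constants is Gaussian \citep{CHR}.

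\subsubsection{Log-correlated fields}
Barriers and ballot estimates are standard tools in this subject, developed by \citet{Bramson}, \citet{Aidekon}, and \citet{BDZ}; Section~\ref{sec:est} adapts them. \citet{Schweiger} treated the maximum of the four-dimensional membrane model. The coarse-grained second moment argument in Section~\ref{sec:heavy} follows \citet{Kistler}. Critical chaos was constructed by \citet{DRSV}, along planar Brownian paths by \citet{RV}, and for singular reference measures by \citet{Lacoin}. \citet{ADG} studied an elliptic analogue of \eqref{eq:liouville} on $\R^4$ for smaller exponents.

\subsubsection{Homogenization of obstacles}
That many small obstacles can produce a zeroth-order term in the limit goes back to \citet{DML} and \citet{CM}; see \citet{CafMel} for stationary random obstacles. Working with energies on the probability space follows \citet{PV}. We use the notion of gradient flow in \citet{Brezis}.

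\subsection{Notation and conventions}

\begin{itemize}
\item $X$ is simple random walk, with expectation $\mathbf E_x$ and $k$-step kernel $p_k$. We write $L\coloneqq I-P$, $\xi\coloneqq-\zeta$, and $Q_K\coloneqq[-K,K]^4\cap\Z^4$.
\item We use the bounds $p_k(y)\leq Ck^{-2}e^{-c|y|^2/k}$ and $G(y)=\sG(y)+O(|y|^{-4})$, where $\sG(y)\coloneqq2/(\pi^2|y|^2)$; see \citet{LL}. Our normalization gives $\nu^2\int_{a<|y|<b}\sG^2=\log(b/a)$.
\item Without a subscript, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\P)$. The norm $\|\cdot\|_p$ is that of $\ell^p(\Z^4)$.
\item The scale $R$ is always large. Constants $c,C$ do not depend on $R$. They may depend on the law and on parameters that are held fixed.
\end{itemize}

\section{Preliminaries}

In this section we rewrite the sandpile as an obstacle problem and define the limit.

\subsection{Optimal stopping}

By \citet[Theorem~3.2]{BPSH},
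\begin{equation}\label{eq:os}
u_t(x)=\sup_{\tau\leq t}\mathbf E_x\sum_{k<\tau}\zeta(X_k)\,,
\end{equation}
where $\tau$ ranges over stopping times. Thus $u_t(x)$ is nondecreasing in $t$, and it is Lipschitz in $\zeta(y)$ with constant $\sum_{k<t}p_k(y-x)$. We write $V_t\coloneqq\sum_{k<t}P^k\zeta$. By \citet[Lemma~3.2(b)]{BP}, if $F$ is Lipschitz in each $\zeta(y)$ with constant $\omega(y)$, then
\begin{equation}\label{eq:conc}
\P(|F-\E F|\geq r)\leq C\exp\bigl\{-c\min\bigl(r^2/\|\omega\|_2^2,\ r/\|\omega\|_\infty\bigr)\bigr\}\,.
\end{equation}

Fix a smooth, radial, radially nonincreasing $\chi:\R^4\to[0,1]$ that equals one for $|y|\leq1$ and zero for $|y|\geq2$. Define
\begin{gather*}
\Gamma(y)\coloneqq\chi(y/R)G(y),\qquad\phi\coloneqq\Gamma*\xi,\qquad m=m(R)\coloneqq2\log R-\tfrac34\log\log R\,,\\
Y\coloneqq\phi-m,\qquad f_R\coloneqq R^2(\zeta+L\phi),\qquad w^R_t\coloneqq u_t+Y\,.
\end{gather*}
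Then \eqref{eq:rec} becomes
\begin{equation}\label{eq:wrec}
w^R_0=Y,\qquad w^R_{t+1}=\max\{Pw^R_t+R^{-2}f_R,\ Y\}\,.
\end{equation}
The continuum counterparts of $\phi$ and $f_R$ are
\[
\Phi\coloneqq-(\chi\sG)*\cW,\qquad f\coloneqq\cW-\tfrac18\Delta\Phi=\kappa*\cW,\qquad\kappa\coloneqq\delta_0+\tfrac18\Delta(\chi\sG)\in C_c^\infty(\R^4)\,.
\]
Since $LG=\delta_0$, the discrete product rule and the expansion of $G$ give
\begin{equation}\label{eq:LGamma}
(\delta_0-L\Gamma)(y)=R^{-4}\kappa(y/R)+O(R^{-5})\one_{\{|y|\leq3R\}}\,.
\end{equation}

\subsection{Stationary fields}\label{ssec:stat}

Fix an arbitrary sequence $R\to\infty$, and take one copy of the scenery for each $R$. Set $\cW_R(\varphi)\coloneqq R^{-2}\sum_y\varphi(y/R)\zeta(y)$. By the central limit theorem and Skorokhod's theorem, the copies can be coupled with $\cW$ so that $\cW_R(\varphi)\to\cW(\varphi)$ in $L^p(\P)$ for all $p<\infty$ and all compactly supported Riemann integrable $\varphi$. We work in this coupling. By \eqref{eq:LGamma}, $f_R(0)\to f(0)$ in $L^2(\P)$.

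Let $\LL_R$ and $\LL$ be the spaces of square-integrable functions of the $R$th scenery and of $\cW$, respectively. Translating the argument turns an element $v$ of either space into a stationary field $v(x)$, which we identify with $v=v(0)$. In particular, $P$ and $L$ act on $\LL_R$. Define
\[
\cD_R(v)\coloneqq R^2\langle v,Lv\rangle=\frac{R^2}8\sum_{i=1}^4\|v(e_i)-v(0)\|^2,\qquad\cD(v)\coloneqq\frac18\E|\nabla v(0)|^2\,.
\]
The same symbols denote the associated bilinear forms. Let $\DD\subset\LL$ be the domain of $\cD$, with norm $(\|v\|^2+\cD(v))^{1/2}$.

A \textbf{test variable} is a function $g$ of finitely many variables $\cW(\varphi_i)$, $\varphi_i\in C_c^\infty$, that is smooth and bounded with bounded derivatives. Write $g_R$ for the same function of the $\cW_R(\varphi_i)$. Test variables form a dense translation-invariant subspace of $\LL$ contained in $\DD$, so they are a core for the gradient. Composing with a smooth truncation shows that every $v\in\DD$ with $v\geq1-M$ is a limit in $\DD$ of test variables $g\geq-M$.

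By Taylor's formula, $g_R\to g$, $R(g_R(e_i)-g_R)\to\partial_ig$, and $R^2Lg_R\to-\frac18\Delta g$ in $L^2(\P)$. Summation by parts therefore shows that
\begin{equation}\label{eq:Dconv}
v_R\to v\in\LL\text{ and }\sup_R\cD_R(v_R)<\infty\quad\Longrightarrow\quad v\in\DD\text{ and }\cD_R(v_R,g_R)\to\cD(v,g)\,.
\end{equation}

\subsection{The Liouville equation}\label{ssec:liouville}

For integers $k\geq1$, let
\[
\sY_k\coloneqq-\cW\bigl((\chi-\chi(e^k\,\cdot))\sG\bigr)-2k\,.
\]
Thus $\sY_k+2k$ is $\Phi(0)$ regularized at scale $e^{-k}$. Let $\widehat\E$ denote expectation when $\cW$ is replaced by $\cW-2\nu^2\chi\sG$. Formally, this is the Cameron--Martin tilt by $e^{2\Phi(0)}$. For $\beta\geq0$ and a test variable $g$, set
\begin{equation}\label{eq:mu}
\mu^\beta(g)\coloneqq\lim_{k\to\infty}\widehat\E\Bigl[(\beta-\sY_k)\,g\,;\ \max_{j\leq k}\sY_j\leq\beta\Bigr]\,.
\end{equation}
This is the rooted form of the derivative martingale of $e^{2\Phi}$, truncated at height $\beta$. The next proposition is proved in Subsection~\ref{ssec:one}.

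\begin{proposition}\label{prop:mu}
The limit \eqref{eq:mu} exists, $\mu^\beta(1)=\beta+O(\log^2(2+\beta))$, and $\mu^\beta$ extends to a bounded linear functional on $\DD$.
\end{proposition}

Consequently $\mu^\beta$ is continuous along sequences that converge in $\LL$ with bounded energy, since they converge weakly in $\DD$. Every $v\geq0$ in $\DD$ is such a limit of positive test variables $(g_j^2+j^{-2})^{1/2}$. Hence $\mu^\beta(v)$ is nonnegative and nondecreasing in $\beta$ when $v\geq0$. For $v\in\DD$ define
\[
\cM(v)\coloneqq\sup_{\beta,M}\mu^\beta\bigl(e^{-2(v\vee(-M))}\bigr),\qquad\cE(v)\coloneqq\tfrac12\cD(v)+\tfrac12\cM(v)\,,
\]
and put $\cE\coloneqq\infty$ outside $\DD$. Then $\cE$ is lower semicontinuous on $\LL$, and $\cM(v+c)=e^{-2c}\cM(v)$. Jensen's inequality gives $\cM>0$.

Writing $h=w-\Phi$ turns \eqref{eq:liouville} into $\partial_Tw=\frac18\Delta w+f+e^{-2w}\,{:}e^{2\Phi}{:}$. This is the gradient flow of $\cE$ with forcing $f$.

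\begin{definition}\label{def:sol}
A \textbf{solution} of \eqref{eq:liouville} is a family $h_T=w_T-\Phi$, where $w:(0,\infty)\to\LL$ is locally Lipschitz and has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For almost every $T$, we have $\cE(w_T)<\infty$ and
\begin{equation}\label{eq:vi}
\cE(z)\geq\cE(w_T)+\langle f-\dot w_T,z-w_T\rangle\qquad\text{for all }z\in\LL\,.
\end{equation}
\item For every $M$, we have $\|(w_T+M)_+\|\to0$ as $T\downarrow0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:unique}
There is at most one solution.
\end{lemma}

\begin{proof}
Let $w$ and $w'$ satisfy (i) and (ii). The supremum defining $\cM$ is a monotone limit, so $\cE(v\wedge v')+\cE(v\vee v')=\cE(v)+\cE(v')$ on $\DD$. Take $z=w_T\wedge w'_{T+\delta}$ in the inequality for $w$ and $z=w_T\vee w'_{T+\delta}$ in the inequality for $w'$. Adding the two shows that $\|(w_T-w'_{T+\delta})_+\|$ is nonincreasing in $T$. By (ii), its limit as $T\downarrow0$ is at most $\|(-M-w'_\delta)_+\|$ for every $M$, and is therefore zero. Letting $\delta\downarrow0$ gives $w\leq w'$, and symmetry finishes the proof.
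\end{proof}

\section{Basic estimates}\label{sec:est}

From here until the end of Section~\ref{sec:limit}, assume that $\theta_*>2G(0)$.

\subsection{Ballot estimates}

Smooth cutoffs lead to random walks that are observed partway through a step. We first extend the usual ballot estimates to such walks.

\begin{lemma}\label{lem:ballot}
Let $\mathcal F_1,\mathcal F_2,\ldots$ be independent $\sigma$-fields, and let $(\eta_j,\eta_j')$ be a positively associated $\mathcal F_j$-measurable pair. Suppose that
\[
\E e^{(|\eta_j|+|\eta'_j|)/C_0}\leq C_0,\qquad\Var(\eta_j+\eta_j')\geq1/C_0,\qquad\sum_j|\E(\eta_j+\eta_j')|\leq C_0\,.
\]
Let $S_k\coloneqq\sum_{j\leq k}(\eta_j+\eta'_j)$ and $Z_k\coloneqq S_k-\eta_k'$. For $a,b\geq0$ and $\tau\coloneqq\min\{k\geq1:Z_k>a\}$, the following hold, with constants depending only on $C_0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\P(\tau>k)\leq C(1+a)k^{-1/2}$.
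\item $\P(\tau>k,\ Z_k\geq a-b)\leq C(1+a)(1+b)^2k^{-3/2}$.
\item Let $F$ be bounded, and suppose that $F_k\coloneqq\E[F\mid\mathcal F_1,\ldots,\mathcal F_k]$ converges to $F$ exponentially fast in $L^2$. Then $\E[(a-Z_k)F;\tau>k]$ converges as $k\to\infty$. For $F=1$ it is bounded by $C(1+a)$, and its limit is $a+O(\log^2(2+a))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_k\coloneqq\max_{j\leq\tau\wedge k}(|\eta_j|+|\eta'_j|)$. Then $|S_\tau-a|\leq3W_k$ on $\{\tau\leq k\}$, and $S_k\leq a+W_k$ on $\{\tau>k\}$. Optional stopping gives $|\E S_{\tau\wedge k}|\leq C_0$, so
\begin{equation}\label{eq:optional}
\E[(a-S_k)_+;\tau>k]=a+O(1+\E W_k)\,.
\end{equation}
By positive association, the left side is at least $\E(a-S_k)_+\,\P(\tau>k)\geq c\sqrt k\,\P(\tau>k)$ for $k\geq C$. Grouping the indices dyadically gives $\E W_k\leq C\sum_{2^i\leq k}(i+1)\P(\tau\geq2^i)$. Bounding these probabilities by one yields $\P(\tau>k)\leq C(1+a+\log^2k)k^{-1/2}$. Inserting this improved bound yields $\E W_\infty\leq C\log^2(2+a)$, and (a) follows.

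For (b), we may assume that $k$ is large. Let $l\coloneqq\lfloor k/3\rfloor$. The event implies that $\tau>l$, that $Z_{k-j}-Z_k\leq b$ for $1\leq j\leq l$, and that $Z_k\in[a-b,a]$. The first two events are independent. Part (a) applies to both, after reversing the order and the signs in the second. Given the first $l$ and the last $l+1$ pairs, the third event has probability at most $C(1+b)k^{-1/2}$ by the Berry--Esseen theorem.

For (c), replacing $Z_k$ by $S_k$ costs $O(\P(\tau\geq k))$, and replacing $F$ by $F_k$ costs $o(1)$. The $k$th increment of the sequence $\E[(a-S_k)F_k;\tau>k]$ is
\[
\E[(a-S_k)(F_k-F_{k-1});\tau>k]-\E(\eta_k+\eta'_k)\,\E[F_{k-1};\tau\geq k]-\E[(a-S_k)F_{k-1};\tau=k]\,.
\]
Each term is absolutely summable, the last because $\E|S_\tau-a|<\infty$. The claims for $F=1$ follow from \eqref{eq:optional}.
\end{proof}

We now decompose $\phi$ into scales. Let $n\coloneqq\lfloor\log R\rfloor$ and $\lambda\coloneqq m/n=2+O(n^{-1}\log n)$. Set $r_i\coloneqq Re^{-i}$ for $i\leq n/2$ and $r_i\coloneqq e^{n-i}$ for $n/2<i\leq n$. The \textbf{blocks} are
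\[
\cA_1\coloneqq\{r_1\leq|y|<2R\},\qquad\cA_i\coloneqq\{r_i\leq|y|<r_{i-1}\}\ \ (1<i<n),\qquad\cA_n\coloneqq\{|y|<r_{n-1}\}\,.
\]
Let $\phi_n\coloneqq\phi$ and, for $0\leq i<n$, let
\[
\phi_i(x)\coloneqq\sum_y\bigl(\chi(y/R)-\chi(y/r_i)\bigr)G(y)\xi(x+y)\,.
\]
The coefficients of $\phi_i$ equal $\Gamma$ on blocks before $\cA_i$, lie between $0$ and $\Gamma$ on $\cA_i$, and vanish on later blocks. Define
\[
Y_i\coloneqq\phi_i-\lambda i,\qquad A\coloneqq\max_{1\leq i\leq n}Y_i,\qquad d_i\coloneqq1+i\wedge(n-i),\qquad\varpi_k\coloneqq(1+k)^{-3/2}e^{-\lambda^2k/2}\,.
\]
Note that $Y_n=Y$. Since $\lambda^2n/2=2n-\frac32\log n+O(1)$ and $n^{k/n}\leq1+k$,
\begin{equation}\label{eq:varpi}
\varpi_k\leq Ce^{-2k},\qquad\varpi_k\varpi_{n-k}\leq CR^{-2}d_k^{-3/2}\qquad(0\leq k\leq n)\,.
\end{equation}

A \textbf{chain} of length $k$ around $x$ consists of consecutive blocks $x+\cA_{i+1},\ldots,x+\cA_{i+k}$. For $1\leq j\leq k$, let $Z_j+\lambda j$ be the part of the sum $\phi_{i+j}(x)$ that comes from these blocks. Put
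\[
\cB(a,b)\coloneqq\Bigl\{\max_{j\leq k}Z_j\leq a,\ Z_k\geq a-b\Bigr\}\,.
\]
A linear statistic $\ell=\sum_y\omega(y)\xi(y)$ has \textbf{scale} $r\geq1$ around $x$ if $|\omega(y)|\leq Cr(r+|y-x|)^{-3}$.

\begin{lemma}\label{lem:chain}
There is $\eps_0>0$ with the following property. If $\ell$ has scale $r$ around $x$ and $\|\omega\|_\infty\leq\eps_0$, then, for every chain of length $k$ around $x$ and all $a,b\geq0$,
\[
\E[e^\ell;\cB(a,b)]\leq C(1+a)(1+b)^2e^{-\lambda(a-b)}\varpi_k\,,
\]
uniformly in $r$. For several chains on disjoint sets of sites, the bounds multiply.
\end{lemma}

\begin{proof}
Tilt the scenery by $e^{\lambda Z_k+\ell}$. The tilted law is a product measure. Since $\theta_*>2G(0)$, for small $\eps_0$ all its tilt parameters lie in a compact subset of $(-\theta_0,\theta_*)$. For such a parameter $\theta$, the tilted mean of $\xi(0)$ is $\nu^2\theta+O(\theta^2)$, and $\log\E e^{\theta\xi(0)}=\nu^2\theta^2/2+O(|\theta|^3)$. Moreover,
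\[
\sum_j\Bigl|\nu^2\sum_{\cA_j}\Gamma^2-1\Bigr|+\sum_y\Gamma(y)^3+\|\omega\|_2+\sum_j\|\omega\one_{x+\cA_j}\|_2\leq C\,.
\]
It follows that $\E e^{\lambda Z_k+\ell}\leq Ce^{-\lambda^2k/2}$, and that $Z$ satisfies the hypotheses of Lemma~\ref{lem:ballot} under the tilted law. Association holds by Harris's inequality, as all coefficients are nonnegative. Now use Lemma~\ref{lem:ballot}(b) and the bound $e^{-\lambda Z_k}\leq e^{-\lambda(a-b)}$ on $\cB(a,b)$. The last assertion holds because $e^\ell$ factorizes over sites.
\end{proof}

\subsection{Sites above the barrier}

The part of the obstacle where $A>\beta$ can be cleared at small cost.

\begin{lemma}\label{lem:cover}
Let $M\geq0$. For all large $\beta$ there is $v\in\LL_R$ such that
\[
v\geq(Y+M)_+\one_{\{A>\beta\}},\qquad\cD_R(v)+\|v\|^2\leq C(M)e^{-\beta/16}\,.
\]
\end{lemma}

\begin{proof}
Let $y_i\coloneqq\beta\vee4\log d_i$. On $\{A>\beta\}$ there is an index $i$ with $A=Y_i>y_i$ or with $\beta<A=Y_i\leq y_i$. We treat these cases by functions $v_1$ and $v_2$, and take $v=v_1+v_2$.

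\step1 Let $\vartheta(s)\coloneqq1\wedge(2-|s|)_+$. For integers $y\geq y_i$, set
\[
F_{i,y}\coloneqq\vartheta\Bigl(\max_{1\leq j\leq i}Y_j-y\Bigr)\wedge\vartheta(Y_i-y),\qquad v_1\coloneqq\sup_{i,y}\,(y+M)F_{i,y}\,.
\]
If $A=Y_i>y_i$, then $F_{i,\lceil A\rceil}=1$, so $v_1\geq(Y+M)_+$.

The event $\{F_{i,y}\neq0\}$ implies $\cB(y+2,4)$ for the chain of the first $i$ blocks. For a unit vector $e$,
\[
|F_{i,y}(e)-F_{i,y}(0)|^2\leq\sum_{j\leq i}|\phi_j(e)-\phi_j(0)|^2\bigl(\one_{\{F_{i,y}(0)\neq0\}}+\one_{\{F_{i,y}(e)\neq0\}}\bigr)\,.
\]
The statistic $r_j(\phi_j(e)-\phi_j(0))$ has scale $r_j$. Apply Lemma~\ref{lem:chain} to small positive and negative multiples of it. With \eqref{eq:varpi}, this gives
\[
\cD_R(F_{i,y})+\|F_{i,y}\|^2\leq C\sum_{j\leq i}e^{2j}\,ye^{-\lambda y}\varpi_i\leq Cye^{-\lambda y}\,.
\]
Both $\cD_R$ and $\|\cdot\|^2$ are subadditive under suprema. Hence
\[
\cD_R(v_1)+\|v_1\|^2\leq C\sum_ie^{-y_i}\leq Ce^{-\beta/2}\sum_id_i^{-2}\leq Ce^{-\beta/2}\,.
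\]

\step2 Let $E_i\coloneqq\{\beta<A=Y_i\leq y_i,\ Y\geq-M\}$ and $v_2\coloneqq\max_i(y_i+M)\one_{E_i}$. The event $E_i$ is empty unless $d_i>e^{\beta/4}$. For $j>i$, write $Y_j=Y_i+\ell+Z_{j-i}$. Here $Z$ belongs to the chain of the last $n-i$ blocks, and $\ell$ is the part of $\phi-\phi_i$ coming from $\cA_i$. It has scale $r_i$, so its coefficients are at most $\eps_0/5$ when $\beta$ is large.

Suppose that $E_i$ occurs with $Y_i\in(y-1,y]$ and $|\ell|\in[q,q+1)$, where $y$ and $q$ are integers. Then the first $i$ blocks satisfy $\cB(y,1)$, and the last $n-i$ blocks satisfy $\cB(q+2,y+2q+M+3)$. Apply Lemma~\ref{lem:chain} together with $\one_{\{|\ell|\geq q\}}\leq e^{-5q}(e^{5\ell}+e^{-5\ell})$. Summing over $q$ and $y$ gives $\P(E_i)\leq Cy_i^5\varpi_i\varpi_{n-i}$. Since $\cD_R\leq2R^2\|\cdot\|^2$,
\[
\cD_R(v_2)+\|v_2\|^2\leq C\sum_{d_i>e^{\beta/4}}d_i^{-3/2}\log^7d_i\leq Ce^{-\beta/16}\,.\qedhere
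\]
\end{proof}

\subsection{Two-point estimate}

Fix $M,\beta\geq0$ and let
\[
E\coloneqq\{A\leq\beta,\ Y\geq-M\},\qquad\rho_*\coloneqq R^2\one_E\,.
\]
For $\Lambda\geq1$, let $G_\Lambda$ denote the operator $(\Lambda+R^2L)^{-1}$ and its kernel. This kernel has total mass $1/\Lambda$ and satisfies $0\leq G_\Lambda\leq R^{-2}G$.

\begin{lemma}\label{lem:two}
We have $\langle\rho_*,G_1\rho_*\rangle\leq C$ and
\[
\lim_{K,\Lambda\to\infty}\limsup_{R\to\infty}\sum_{x\notin Q_K}G_\Lambda(x)\,\E[\rho_*(0)\rho_*(x)]=0\,.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:chain} gives $\P(E)\leq CR^{-2}$. Thus each fixed $x$ contributes $O(1)$. By independence, the sites with $|x|\geq4R$ contribute $O(1/\Lambda)$ in total.

Suppose that $K_0\leq|x|<4R$, where $K_0$ is a large constant. Let $i\geq1$ be minimal with $r_i\leq|x|/2$, and let $k\coloneqq(i-4)_+$. We use three disjoint chains: the first $k$ blocks around $0$, and the last $n-i$ blocks around each $z\in\{0,x\}$. Let $\ell_z$ be the part of $\phi(z)$ coming from the first $i$ blocks around $z$, minus $\phi_k(0)$. It has scale $|x|$ around both points. For $j>i$,
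\[
Y_j(z)=Y_k(0)+\ell_z+Z^z_{j-i}+O(1)\,,
\]
where $Z^z$ belongs to the inner chain around $z$.

Suppose that $E$ occurs at both $0$ and $x$, with $\beta-Y_k(0)\in[p,p+1)$ and $|\ell_0|+|\ell_x|\in[q,q+1)$. The outer chain then satisfies $\cB(\beta,p+1)$, and each inner chain satisfies $\cB(p+q+C,2q+2C)$. Apply Lemma~\ref{lem:chain} with $\ell=\pm5\ell_0\pm5\ell_x$, which is allowed for large $K_0$. We obtain
\[
R^{-4}\E[\rho_*(0)\rho_*(x)]\leq C\varpi_k\varpi_{n-i}^2\sum_{p,q\geq0}(1+p+q)^8e^{-\lambda p+(2\lambda-5)q}\leq CR^{-2}|x|^{-2}d_i^{-3/2}\,,
\]
by \eqref{eq:varpi}. The sites with a given value of $i$ therefore contribute at most $C\min\{d_i^{-3/2},e^{2i}/\Lambda\}$. If $x\notin Q_K$, then $n-i\geq\log K-C$. Summing over $i$ proves both claims.
\end{proof}

\subsection{One-point asymptotics}\label{ssec:one}

Let $\Psi:\R^{Q_K}\to[0,\infty)$ vanish on $\{\psi(0)\leq0\}$ and be Lipschitz on $\{\psi(0)\leq b\}$ for every $b$.

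\begin{proposition}\label{prop:one}
There is a function $\alpha_\Psi:[0,\infty)\to[0,\infty)$, nondecreasing both in its argument and in $\Psi$, with the following property. Let $M\geq0$ and $\beta\geq1$, let $F\geq0$ and $g\geq-M$ be test variables, and set
\[
I_R\coloneqq R^2\,\E\bigl[F_R\,\Psi\bigl((Y(x)-g_R(x))_{x\in Q_K}\bigr);\ A\leq\beta\bigr]\,.
\]
Then, for every $b\geq0$,
\begin{align*}
\limsup_{R\to\infty}I_R&\leq\alpha_\Psi(\beta+M+1)\,\mu^{\beta+1}(Fe^{-2g})\,,\\
\liminf_{R\to\infty}I_R&\geq\alpha_\Psi(b)\,\mu^{\beta-1}\bigl(F(e^{-2g}-e^{2(b+1-\beta)})\bigr)\,.
\end{align*}
For $\Psi(\psi)=\psi(0)_+\wedge1$, we have $\alpha_\Psi(b)>0$ for large $b$.
\end{proposition}

\begin{proof}
We first construct the limits at the largest and smallest scales, and then join them by a Brownian motion.

\step1 Under $\widehat\E$, the sequence $\sY_k$ satisfies the hypotheses of Lemma~\ref{lem:ballot}, with $\sigma$-fields generated by the noise on $\{|y|\geq e^{-1}\}$ and on the annuli $\{e^{-j}\leq|y|<e^{1-j}\}$, $j\geq2$. Part (c) of that lemma shows that the limit \eqref{eq:mu} exists and that $\mu^\beta(1)=\beta+O(\log^2(2+\beta))$.

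Let $\E^\circ$ be the product measure in which $\xi(y)$ is tilted by $e^{2G(y)\xi(y)}$. Set $Z^\circ_0\coloneqq0$ and, for $l\geq1$ and $x\in Q_K$,
\[
Z^\circ_l\coloneqq2l-\sum_y\chi(e^{-l}y)G(y)\xi(y),\qquad\Xi(x)\coloneqq\sum_y\bigl(G(y-x)-G(y)\bigr)\xi(y)\,.
\]
Lemma~\ref{lem:ballot} applies to $Z^\circ$, with the annuli taken in increasing order. The part of $\Xi(x)$ coming from $|y|\geq e^l$ is $O(e^{-l})$ in $L^2$. Hence
\[
\alpha^N(b)\coloneqq\int_0^be^{-2y}\,\E^\circ\Bigl[(b-y-Z^\circ_{N-1})\,\Psi(y+\Xi);\ \max_{l<N}Z^\circ_l\leq b-y\Bigr]dy
\]
converges as $N\to\infty$. We put $\alpha^N(b)\coloneqq0$ for $b<0$. Finally, expanding the logarithmic moment generating function gives $\E e^{2\phi}=(c_1+o(1))R^2$ for some $c_1>0$. Define $\alpha_\Psi\coloneqq c_1\sqrt{2/\pi}\,\lim_N\alpha^N$. It has the stated monotonicity, and the stated positivity follows from Lemma~\ref{lem:ballot}(c).

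\step2 Let $\widetilde\E$ be the expectation tilted by $e^{2\phi}$. Since $e^{-2m}\sim R^{-4}n^{3/2}$,
\begin{equation}\label{eq:tilted}
I_R=(c_1+o(1))\,n^{3/2}\,\widetilde\E\bigl[e^{-2Y}F_R\Psi(Y-g_R);\ A\leq\beta\bigr]\,.
\end{equation}
The integrand vanishes unless $-M<Y\leq\beta$. Apart from the indicator, it is bounded and Lipschitz in this range. Thus events of probability $O(n^{-2})$ are negligible, and so are errors of size $O(n^{-2})$ outside the indicator.

Let $N\coloneqq\lfloor\sqrt n\rfloor$. Divide the lattice into the \emph{top} $\{|y|\geq Re^{-N}\}$, the \emph{bottom} $\{|y|<e^N\}$, and the remaining \emph{middle}. On the bottom, $\widetilde\E$ agrees with $\E^\circ$. We make three replacements. Each has error $O(e^{-cN})$ outside an event of probability $O(e^{-cN})$.
\begin{itemize}
\item Replace $g_R(x)$ by $g_R(0)$, and keep only the top in the sums defining $F_R$ and $g_R(0)$.
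\item Keep only the bottom in $Y(x)-Y(0)$.
\item Replace these top sums, and the top and middle parts of all the $\phi_j$, by the corresponding integrals of an independent white noise with law $\widehat\E$.
\end{itemize}
The first two follow by computing means and variances. For the third we use Yurinskii's coupling \citep[Chapter~10, Theorem~10]{Pollard}. It implies that a sum of independent vectors in $\R^p$, whose centered third absolute moments add up to $\eps$, is within Prokhorov distance $C(p\eps)^{1/5}$ of the Gaussian vector with the same mean and covariance. Here $p\leq Cn$ and $\eps\leq Cn^{3/2}e^{-2N}$. The means and covariances differ from their continuum values by $O(e^{-N})$.

\step3 Let $S+2N$ and $S'+2N$ be the top and bottom parts of $\phi$. After the replacements, the middle part is $B_{\bar s}+2\bar s$. Here $\bar s\coloneqq\log R-2N$, and $B$ is an independent standard Brownian motion indexed by the logarithm of the inverse radius. Thus
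\[
Y=S+B_{\bar s}+S'+\tfrac34\log\log R\,.
\]
Outside a negligible event, $Y_j=\sY_j+o(1)$ for $j\leq N$, and $Y_{n-l}=Y+Z^\circ_l+o(1)$ for $l<N$. The maximum of the remaining $Y_j$ is $S+\max_{[0,\bar s]}B+O(\log n)$. So, up to negligible events, $\{A\leq\beta\}$ lies between the two events
\[
\Bigl\{\max_{j\leq N}\sY_j\leq\beta\pm1\Bigr\}\cap\Bigl\{\max_{l<N}Z^\circ_l\leq\beta\pm1-Y\Bigr\}\cap\Bigl\{\max_{[0,\bar s]}B\leq-S\pm C\log n\Bigr\}\,.
\]

Condition on the top and the bottom. For $a,a'>0$, the density of $B_{\bar s}$ at $a-a'$ on the event $\{\max B\leq a\}$ is
\[
(2\pi\bar s)^{-1/2}e^{-(a-a')^2/(2\bar s)}\bigl(1-e^{-2aa'/\bar s}\bigr)\,.
\]
We have $|S|,|S'|\leq n^{1/3}$ except with superpolynomially small probability. For bounded $y$, the density of $Y$ at $y$ on the third event is therefore
\[
(1+o(1))\sqrt{2/\pi}\,n^{-3/2}\,\bigl(-S+O(\log n)\bigr)_+\bigl(S'+O(\log n)\bigr)_+\,.
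\]
Replace the last two factors by $\beta\pm1-\sY_N$ and $\beta\pm1-y-Z^\circ_{N-1}$. By Lemma~\ref{lem:ballot}(a) and (c), this changes \eqref{eq:tilted} by $O(N^{-1/2}\log n)=o(1)$. Now integrate over $y$, shift $y$ by $g$, and restore the exponentially small parts of $F$, $g$, and $\Xi$. Up to $o(1)$, we find that $I_R$ lies between the two numbers
\[
c_1\sqrt{2/\pi}\ \widehat\E\Bigl[(\beta\pm1-\sY_N)\,Fe^{-2g}\,\alpha^N(\beta\pm1-g);\ \max_{j\leq N}\sY_j\leq\beta\pm1\Bigr]\,.
\]
By monotonicity, $\alpha^N(\beta+1-g)\leq\alpha^N(\beta+M+1)$ and $e^{-2g}\alpha^N(\beta-1-g)\geq\alpha^N(b)(e^{-2g}-e^{2(b+1-\beta)})$. Letting $R\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mu}]
By Step~1 above, only boundedness remains. Take $M=0$, $g=0$, $\Psi=\psi(0)_+\wedge1$, and $\beta$ large. For a test variable $F\geq0$, Proposition~\ref{prop:one}, the Cauchy--Schwarz inequality, and Lemma~\ref{lem:two} give
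\begin{equation}\label{eq:rholower}
c\,\mu^{\beta-1}(F)\leq\liminf_{R\to\infty}\langle F_R,\rho_*\rangle\leq C\bigl(\|F\|^2+\cD(F)\bigr)^{1/2}\,.
\end{equation}
For signed $F$, apply this to $(F^2+\eps^2)^{1/2}$ and let $\eps\downarrow0$. Smaller values of $\beta$ follow by monotonicity.
\end{proof}

\section{Homogenization of the obstacle}\label{sec:hom}

We show that the constraint $v\geq Y$ turns into the exponential term $\cM$.

\subsection{Local obstacle problems}

For $\psi:\Z^4\to\R$ and a finite set $S$, let
\[
v_S(x)\coloneqq\sup_\tau\mathbf E_x[(\psi_+\one_S)(X_\tau)],\qquad\sq_S\coloneqq Lv_S=(\psi_+\one_S-Pv_S)_+\,,
\]
where $\tau$ ranges over bounded stopping times. The last identity follows from $v_S=\max\{\psi_+\one_S,Pv_S\}$. It shows that $0\leq\sq_S\leq\psi_+$, that $\sq_S$ is Lipschitz in $\psi$, and that $v_S=\psi$ wherever $\sq_S>0$. It also shows that
\begin{equation}\label{eq:monotone}
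S\subseteq S'\quad\Longrightarrow\quad\sq_{S'}\leq\sq_S\text{ on }S\,.
\end{equation}
Since $v_S$ is nonnegative and superharmonic, $G*\sq_S\leq v_S$. For $y\in Q_K$ we have $Q_K\subseteq y+Q_{2K}$. Hence \eqref{eq:monotone} gives
\begin{equation}\label{eq:near}
\sq_{Q_{2K}}(0)>0\quad\Longrightarrow\quad\sum_{y\in Q_K}G(y)\,\sq_{y+Q_{2K}}(y)\leq v_{Q_K}(0)=\psi(0)\,.
\end{equation}

Let $\alpha_K$ be the function of Proposition~\ref{prop:one} for $\Psi(\psi)=\psi(0)\sq_{Q_K}(0)$. It is nonincreasing in $K$ by \eqref{eq:monotone}. Define
\[
\alpha_\infty(b)\coloneqq\inf_K\alpha_K(b),\qquad\alpha_*\coloneqq\sup_b\alpha_\infty(b)\in[0,\infty]\,.
\]
This constant does not depend on the sequence of scales $R$.

\subsection{Convergence of the energies}

\begin{proposition}\label{prop:gamma}
We have $\alpha_*>0$, and the following hold for $v\in\LL$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $v_R\in\LL_R$ satisfy $v_R\geq Y$, $\|v_R-v\|\to0$, and $\sup_R\cD_R(v_R)<\infty$, then $v\in\DD$ and
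\[
\liminf_{R\to\infty}\cD_R(v_R)\geq\cD(v)+\alpha_*\cM(v)\,.
\]
\item If $v\in\DD$ and $\alpha_*\cM(v)<\infty$, then there are $v_R\geq Y$ in $\LL_R$ with $\|v_R-v\|\to0$ and
\[
\limsup_{R\to\infty}\cD_R(v_R)\leq\cD(v)+\alpha_*\cM(v)\,.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For $\psi\in\LL_R$ and $\Lambda\geq1$, define the cost
\begin{equation}\label{eq:cost}
\cC_\Lambda(\psi)\coloneqq\min\{\cD_R(z)+\Lambda\|z\|^2:z\in\LL_R,\ z\geq\psi\}\,.
\end{equation}
In the first two steps we estimate this cost for $\psi\coloneqq Y-g_R$, where $g\geq-M$ is a test variable. The last two steps deduce (a) and (b).

\step1 We prove that, given $M,\beta,b$, and $\eps>0$, there is $\Lambda$ independent of $g$ such that
\begin{equation}\label{eq:costlower}
\liminf_{R\to\infty}\cC_\Lambda(\psi)\geq\alpha_\infty(b)\,\mu^{\beta-1}\bigl(e^{-2g}-e^{2(b+1-\beta)}\bigr)-\eps\,.
\end{equation}
For any $\rho\geq0$ in $\LL_R$, completing the square gives $\cC_\Lambda(\psi)\geq2\langle\rho,\psi\rangle-\langle\rho,G_\Lambda\rho\rangle$. Take $\rho\coloneqq R^2\sq_{Q_{2K}}(0)\one_{\{A\leq\beta\}}$, which is at most $(\beta+M)\rho_*$. By \eqref{eq:near}, the sites of $Q_K$ contribute at most $\langle\rho,\psi\rangle$ to
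\[
\langle\rho,G_\Lambda\rho\rangle=\sum_xG_\Lambda(x)\E[\rho(0)\rho(x)]\,.
\]
By Lemma~\ref{lem:two}, the other sites contribute at most $\eps$ in the limit, if $K$ and $\Lambda$ are large. Proposition~\ref{prop:one}, applied to the nonnegative quantity $\langle\rho,\psi\rangle$, now gives \eqref{eq:costlower}.

\step2 We prove that, for all $K$, all $\Lambda$, and all large $\beta$,
\begin{equation}\label{eq:costupper}
\limsup_{R\to\infty}\cC_\Lambda(\psi)^{1/2}\leq\bigl(\alpha_K(\beta+M+1)\,\mu^{\beta+1}(e^{-2g})\bigr)^{1/2}+C(M)\Lambda^{1/2}e^{-\beta/32}\,.
\end{equation}
Let $z$ be the minimizer and let $\rho\coloneqq(\Lambda+R^2L)z$. The first-order conditions are $\rho\geq0$ and $\rho(z-\psi)=0$. Hence $z=G_\Lambda\rho\geq0$ and $\cC_\Lambda(\psi)=\langle\rho,\psi\rangle$.

The process $(1+\Lambda R^{-2})^{-k}z(X_k)$ is a supermartingale, and the walk eventually leaves $Q_K$ forever. Therefore $Pz(0)\geq Pv_{Q_K}(0)-o(1)\max_{Q_K}\psi_+$, with a deterministic $o(1)$. Since $z(0)=\psi(0)$ when $\rho>0$, it follows that
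\[
R^{-2}\rho\leq\sq_{Q_K}(0)+o(1)\max_{Q_K}\psi_+\,.
\]
Lemma~\ref{lem:chain}, applied to small multiples of $\phi(x)-\phi(0)$, gives $\E[\rho_*\max_{Q_K}\psi_+]\leq C$. By Proposition~\ref{prop:one},
\[
\limsup_{R\to\infty}\langle\rho,\psi\one_{\{A\leq\beta\}}\rangle\leq\alpha_K(\beta+M+1)\,\mu^{\beta+1}(e^{-2g})\,.
\]
If $v'$ is the function from Lemma~\ref{lem:cover}, then the Cauchy--Schwarz inequality gives
\[
\langle\rho,\psi\one_{\{A>\beta\}}\rangle\leq\langle\rho,v'\rangle\leq\cC_\Lambda(\psi)^{1/2}\bigl(C(M)\Lambda e^{-\beta/16}\bigr)^{1/2}\,.
\]
Adding these two bounds and solving the quadratic inequality proves \eqref{eq:costupper}.

If $\alpha_*$ were zero, then letting $K\to\infty$ and then $\beta\to\infty$ would give $\cC_1(Y+1)\to0$. Take $\rho_*$ with $M=0$ and $\beta$ large. Then $\E\rho_*\leq\langle\rho_*,Y+1\rangle\leq C\cC_1(Y+1)^{1/2}$ by Lemma~\ref{lem:two}. This contradicts \eqref{eq:rholower} with $F=1$. Thus $\alpha_*>0$.

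\step3 We prove (a). By \eqref{eq:Dconv}, $v\in\DD$. Truncating $v_R$ from below preserves the constraint and does not increase the energy. Also, $\cD$ and $\cM$ of the truncations of $v$ converge to $\cD(v)$ and $\cM(v)$. So we may assume that $v\geq1-M$. For a test variable $g\geq-M$,
\[
\cD_R(v_R)\geq2\cD_R(v_R,g_R)-\cD_R(g_R)+\cC_\Lambda(Y-g_R)-\Lambda\|v_R-g_R\|^2\,.
\]
Choose $\Lambda$ as in Step~1. Let $R\to\infty$, and then let $g\to v$ in $\DD$. This gives
\[
\liminf_{R\to\infty}\cD_R(v_R)\geq\cD(v)+\alpha_\infty(b)\,\mu^{\beta-1}\bigl(e^{-2v}-e^{2(b+1-\beta)}\bigr)-\eps\,.
\]
Let $\eps\downarrow0$, then $\beta\to\infty$ using $\mu^\beta(1)=O(\beta)$, and finally $b\to\infty$.

\step4 We prove (b). By truncation and a diagonal argument, we may again assume that $v\geq1-M$. Given $j\geq1$, set $\Lambda=j$. In \eqref{eq:costupper} choose, in this order, $\beta$ large, $K$ large, and a test variable $g^j\geq-M$ close to $v$ in $\DD$. We can arrange that $g^j\to v$ in $\DD$ and that the minimizers $z^j_R$ satisfy
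\[
\limsup_{R\to\infty}\bigl(\cD_R(z^j_R)+j\|z^j_R\|^2\bigr)\leq\alpha_*\cM(v)+1/j\,.
\]
For every $i$,
\[
\limsup_{R\to\infty}|\cD_R(g^j_R,z^j_R)|\leq Cj^{-1/2}\|\Delta g^i\|+C\cD(g^j-g^i)^{1/2}\,,
\]
so the left side tends to zero as $j\to\infty$. The functions $v_R\coloneqq g^j_R+z^j_R\geq Y$, with $j\to\infty$ slowly enough, have the required properties.
\end{proof}

\section{Scaling limit}\label{sec:limit}

\subsection{Compactness}

We must show that a smoothed odometer depends, in the limit, only on the white noise. The use of convexity in the next proof is modeled on \citet[Lemma~3.5]{BP}.

\begin{lemma}\label{lem:compact}
Let $F_R\coloneqq\max_{\omega\in\mathcal K_R}\sum_y\omega(y)\zeta(y)$, where $\mathcal K_R$ is a finite set of finitely supported functions satisfying
\[
|\omega(y)|\leq\bar\omega(y)\coloneqq CR^{-2}e^{-|y|/R},\qquad\|L\omega\|_1\leq C\,.
\]
Then $\Var F_R\leq C$, and a subsequence of $F_R-\E F_R$ converges in $L^2(\P)$ to an element of $\LL$.
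\end{lemma}

\begin{proof}
The variance bound follows from \eqref{eq:conc}.

\step1 Let $1/\delta$ be a large integer. Partition $[-R/\delta,R/\delta)^4$ into cubes of side $\delta R$. Let $\mathsf e_a$ be their indicators, normalized in $\ell^2$, and let $\Pi$ be the orthogonal projection onto their span. Since $\sum\omega L\omega\leq CR^{-2}$, the discrete Poincar\'e inequality gives $\|\omega-\Pi\omega\|_2\leq C\delta$ on the convex hull of $\mathcal K_R$.

Fix a smooth probability density $\varrho$ supported in $\{|z|\leq\delta\}$, and set
\[
F(\zeta)\coloneqq\int F_R\Bigl(\zeta+\sum_az_a\mathsf e_a\Bigr)\varrho(z)\,dz\,.
\]
Then $|F-F_R|\leq C\delta$. The function $F$ is convex and has a measurable subgradient $\omega_\zeta$ in the convex hull of $\mathcal K_R$. Its derivative $J_a$ in the direction $\mathsf e_a$ exists and is bounded. Moving the derivative onto $\varrho$ shows that $J_a$ is Lipschitz in $\zeta(y)$ with constant $C(\delta)\bar\omega(y)$. Put $J\coloneqq\sum_aJ_a\mathsf e_a=\Pi\omega_\zeta$.

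Let $\zeta'$ be obtained by resampling the site $y$, and let $\E_y$ average over $\zeta(y)$. By convexity, $F(\zeta)-F(\zeta')$ is $\zeta(y)-\zeta'(y)$ times a number between $\omega_\zeta(y)$ and $\omega_{\zeta'}(y)$. Splitting according to whether $|\zeta(y)-\zeta'(y)|\leq\delta^{-1/2}$ gives
\[
\sum_y\E\bigl[(\zeta(y)-\zeta'(y))^2(\omega_\zeta(y)-J(y))^2\bigr]\leq C\delta\,.
\]
The same holds with $\zeta$ and $\zeta'$ exchanged. Also, $|J(y)-\E_yJ(y)|\leq C(\delta)R^{-2}\bar\omega(y)(1+|\zeta(y)|)$. Averaging over $\zeta'(y)$, we conclude that
\begin{equation}\label{eq:linear}
\sum_y\|F-\E_yF-\zeta(y)\E_yJ(y)\|^2\leq C\delta+o(1)\,.
\end{equation}

\step2 Expand $F$ in a product orthonormal basis whose one-site basis begins with $1$ and $\zeta(y)/\nu$. A basis function involving a later element at $y$ is orthogonal to both $\E_yF$ and $\zeta(y)\E_yJ(y)$. So, by \eqref{eq:linear}, the part of $F$ that is not multilinear has squared norm at most $C\delta+o(1)$. Since $\sum_y\|F-\E_yF\|^2\leq C$, the terms involving more than $k_0$ sites have squared norm at most $C/k_0$.

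For $1\leq k\leq k_0$, let $\widehat F_k(y_1,\ldots,y_k)$ be the symmetric kernel of multilinear coefficients, set to zero on the diagonals. By \eqref{eq:linear}, its squared $\ell^2$ distance from $\nu\sum_a\mathsf e_a(y_1)\widehat J_{a,k-1}(y_2,\ldots,y_k)$ is at most $C(k)\delta+o(1)$. The diagonals contribute $o(1)$ because $\|\mathsf e_a\|_\infty\to0$. By symmetry, the same holds in each variable, so
\[
\|\widehat F_k-\Pi^{\otimes k}\widehat F_k\|_2^2\leq C(k)\delta+o(1)\,.
\]
By the law of large numbers, the sum of $\prod_i\mathsf e_{a_i}(y_i)\zeta(y_i)$ over distinct sites converges in $L^2(\P)$ to the Wick product of the corresponding white-noise averages.

Given $\eps>0$, choose $k_0$ large and then $\delta$ small. For large $R$, the variable $F_R-\E F_R$ is then within $\eps$ of a fixed bounded, finite-dimensional subset of $\LL$. This proves the lemma.
\end{proof}

Lemma~\ref{lem:compact} applies to $P^jw^R_t+m$ whenever $j\asymp R^2$ and $t\leq CR^2$. Indeed, by \eqref{eq:os}, the relevant functions are
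\[
\omega(y)=\mathbf E_0\sum_{j\leq k<\tau}\one_{\{X_k=y\}}-(p_j*\Gamma)(y),\qquad j\leq\tau\leq j+t\,.
\]
The pointwise bound follows from the heat-kernel estimate. Applying $L$ to the first term gives a difference of two probability measures, and $\|L\Gamma\|_1\leq C$ by \eqref{eq:LGamma}.

\subsection{Bounds on the discrete flow}

Let $\dot w^R_t\coloneqq R^2(w^R_{t+1}-w^R_t)\geq0$. By \eqref{eq:wrec}, the quantity $\dot w^R_t+R^2Lw^R_t-f_R$ is nonnegative. It vanishes unless $w^R_{t+1}=Y$, in which case also $w^R_t=Y$. Therefore
\begin{equation}\label{eq:dvi}
\tfrac12\cD_R(z)\geq\tfrac12\cD_R(w^R_t)+\langle f_R-\dot w^R_t,z-w^R_t\rangle\qquad\text{for all }z\geq Y\text{ in }\LL_R\,.
\end{equation}

\begin{lemma}\label{lem:apriori}
For $0<T_0<T_1$ and $T_0R^2\leq t\leq T_1R^2$,
\[
\|w^R_t\|+\|\dot w^R_t\|+\cD_R(w^R_t)\leq C(T_0,T_1)\,.
\]
Moreover, $\lim_{T\downarrow0}\limsup_{R\to\infty}\|(w^R_{\lfloor TR^2\rfloor}+M)_+\|=0$ for every $M\geq0$.
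\end{lemma}

\begin{proof}
We bound $w^R_t$ from above and from below, and then treat the other two terms.

\step1 Let $z\geq0$ be the minimizer in $\cC_\Lambda(Y+M)$. Then $z\geq Y+M$ and $Pz\leq(1+\Lambda R^{-2})z$. By \eqref{eq:wrec},
\[
(w^R_{t+1}+M-z)_+\leq P(w^R_t+M-z)_++R^{-2}(\Lambda z+|f_R|)\,.
\]
Iterating gives $\|(w^R_t+M)_+\|\leq(1+T\Lambda)\|z\|+CT$ for $t\leq TR^2$. By \eqref{eq:costupper},
\[
\limsup_{R\to\infty}\|z\|\leq C(M,\beta)\Lambda^{-1/2}+C(M)e^{-\beta/32}\,.
\]
This bounds $\|(w^R_t)_+\|$. Letting $T\downarrow0$, then $\Lambda\to\infty$, and then $\beta\to\infty$ proves the last assertion.

\step2 We show that $\E u_t\geq m(\sqrt t)-C$. Take $R=\sqrt j$ for an integer $j$, and take $\rho_*$ with $M=0$ and $\beta$ large. Average over both the walk and the scenery. The sum $R^{-2}\sum_{k<j}\rho_*(X_k)$ has mean at least $c$, by \eqref{eq:rholower}. Its second moment is at most $C\langle\rho_*,G_1\rho_*\rangle\leq C$. Hence the walk visits $\{Y\geq0\}$ before time $j$ with some probability $p\geq c$.

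By \eqref{eq:wrec}, $w^R_t$ is the value of the stopping problem with running reward $R^{-2}f_R$ and terminal reward $Y$. With horizon $3j$, stop at the first such visit. If there is none, walk until time $2j$ and then play optimally. Since $P^jw^R_j$ has bounded variance, this strategy gives
\[
\E w^R_{3j}\geq(1-p)\,\E w^R_j-C\,.
\]
Thus $D(j)\coloneqq(m(\sqrt j)-\E u_j)_+$ satisfies $D(3j)\leq(1-c)D(j)+C$. It is bounded along powers of three, and hence for all large $j$ by monotonicity of $\E u_j$.

Returning to general $R$, we obtain $\E w^R_t\geq-C$ for $t\asymp R^2$. With $j\coloneqq\lfloor t/2\rfloor$, we have
\[
w^R_t\geq P^jw^R_{t-j}+R^{-2}\sum_{k<j}P^kf_R\,.
\]
The right side has bounded variance and its mean is bounded below. Together with Step~1, this bounds $\|w^R_t\|$.

\step3 By \eqref{eq:wrec}, $0\leq\dot w^R_t\leq P^{t-k}\dot w^R_k$ for $k\leq t$. Average over $t/4\leq k<t/2$, and bound every kernel $p_{t-k}(y)$ by $Ct^{-2}e^{-c|y|^2/t}$. The sum telescopes, and
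\[
\|\dot w^R_t\|\leq CR^2t^{-1}\|w^R_{\lceil t/2\rceil}-w^R_{\lceil t/4\rceil}\|\leq C\,.
\]
Finally, \eqref{eq:dvi} with the minimizer in $\cC_1(Y)$ bounds $\cD_R(w^R_t)$.
\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We extract a subsequential limit, identify it, and then read off the three assertions.

\step1 Since $(1-x^j)^2\leq4j(1-x)$ on $[-1,1]$, the spectral theorem gives $\|v-P^jv\|^2\leq4jR^{-2}\cD_R(v)$. Take $j=\lfloor\delta R^2\rfloor$ with $\delta$ small. Lemmas~\ref{lem:compact} and~\ref{lem:apriori} show that, for each $T>0$, the sequence $w^R_{\lfloor TR^2\rfloor}$ is precompact in $L^2(\P)$, with limit points in $\LL$.

By the bound on $\dot w^R$, a subsequence converges locally uniformly in $T$ to a locally Lipschitz $\bar w:(0,\infty)\to\LL$. On each compact time interval, $\dot w^R_{\lfloor TR^2\rfloor}$ converges weakly to $\partial_T\bar w$. By Proposition~\ref{prop:gamma}(a), $\alpha_*\cM(\bar w_T)<\infty$. Since $\cM>0$, we conclude that $0<\alpha_*<\infty$.

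\step2 Let $c_*\coloneqq\frac12\log\alpha_*$ and $w\coloneqq\bar w-c_*$. Then $\frac12\cD(v+c_*)+\frac12\alpha_*\cM(v+c_*)=\cE(v)$. Given $z$ with $\cE(z)<\infty$, insert into \eqref{eq:dvi} the approximations of $z+c_*$ from Proposition~\ref{prop:gamma}(b). Average over the times between $TR^2$ and $(T+\delta)R^2$. Fatou's lemma and Proposition~\ref{prop:gamma}(a) give
\[
\cE(z)\geq\frac1\delta\int_T^{T+\delta}\bigl(\cE(w_s)+\langle f-\dot w_s,z-w_s\rangle\bigr)\,ds\,.
\]
Let $\delta\downarrow0$ and use lower semicontinuity. This proves \eqref{eq:vi} at every Lebesgue point of $\dot w$. Property (ii) of Definition~\ref{def:sol} follows from Lemma~\ref{lem:apriori}. Thus $h_T\coloneqq w_T-\Phi$ is a solution. It is unique by Lemma~\ref{lem:unique}, so $w^R_{\lfloor TR^2\rfloor}\to w_T+c_*$ in $L^2(\P)$ along the whole sequence.

\step3 Approximation by test variables gives $w^R_{\lfloor TR^2\rfloor}(\lfloor Rx\rfloor)\to w_T(x)+c_*$ in $L^2(\P)$ for each $x$, with bounds uniform in $x$. Also $\phi^{(R)}(\varphi)\to\Phi(\varphi)$ for $\varphi\in C_c^\infty$. Since $u_t-m=w^R_t-\phi$,
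\[
(u_{\lfloor TR^2\rfloor}-m-c_*)^{(R)}(\varphi)\to h_T(\varphi)\ \text{ in }L^2(\P),\qquad\E u_{\lfloor TR^2\rfloor}(0)-m-c_*\to\E w_T=\E h_T\,.
\]
By \citet[Theorem~1.3(ii)(c)]{BP}, the centered fields are tight in $H^{-s}_{\rm loc}(\R^4)$ for every $s>0$. The sequence of scales was arbitrary, so (a) follows. Taking $T=1$ and $R=\sqrt t$ gives (b).

\step4 By (b), $\E h_\delta=\log\delta+\E h_1$. The coordinate Lipschitz constants of $u_{\lfloor\delta R^2\rfloor}^{(R)}(\varphi)$ have $\ell^2$ norm at most $C\delta$, and their maximum tends to zero. By \eqref{eq:conc},
\[
\P(|h_\delta(\varphi)-\E h_\delta|\geq r)\leq Ce^{-cr^2/\delta^2}\,.
\]
For $\delta\leq T$, monotonicity of the odometer gives $h_T(\varphi)\geq h_\delta(\varphi)$. For large $x$, choose $\delta$ with $\E h_\delta=1-x$, and take $r=1$. This proves the lower-tail bound in (c).

Finally, let $t\coloneqq\lfloor TR^2\rfloor$ and $t'\coloneqq\lfloor\delta R^2\rfloor$ with $\delta\leq T/2$. Then $u_t\geq V_{t-t'}+P^{t-t'}u_{t'}$. Tested against $\varphi$, the first term converges to a centered Gaussian variable whose variance is bounded below independently of $\delta$. The second term satisfies the same concentration bound as above. Hence
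\[
\P(h_T(\varphi)\geq x+\E h_\delta)\geq ce^{-Cx^2}-Ce^{-cx^2/\delta^2}\,.
\]
For small $\delta$, this is positive for all large $x$. So $h_T(\varphi)$ is unbounded above.
\end{proof}

\section{Heavier exponential tails}\label{sec:heavy}

When $\gamma<2$, the relevant peaks get part of their height from a single site.

\begin{proof}[Proof of Theorem~\ref{thm:heavy}]
Let $a\coloneqq1/\gamma+\gamma/4$.

\step1 By \eqref{eq:os} and the Markov property, $u_t-V_t\leq\mathbf E_0\max_{k\leq t}(-V_{t-k}(X_k))$. For $0<\theta<\gamma$ and $k\leq t$,
\[
\log\E e^{-\theta V_k}\leq\tfrac12\theta^2\Var V_t+C\leq\tfrac14\theta^2\log t+C\,.
\]
Jensen's inequality gives $\E u_t\leq\theta^{-1}\log\sum_{k\leq t}\E e^{-\theta V_k}\leq(1/\theta+\theta/4)\log t+C$. Letting $\theta\uparrow\gamma$ proves the upper bound.

\step2 We construct a set of high peaks that the walk has a reasonable chance of hitting. Let $b\coloneqq(2-\gamma^2/2)/\theta_*$. By the definition of $\theta_*$, there is a sequence $R\to\infty$ along which
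\[
E_0\coloneqq\{\xi(0)\geq b\log R\}\qquad\text{satisfies}\qquad\P(E_0)=R^{\gamma^2/2-2+o(1)}\,.
\]
Under the additional hypothesis of the theorem, every sequence has this property.

Fix a large integer $K$. Let $U_i\coloneqq\{R^{(i-1)/K}\leq|y|<R^{i/K}\}$ and $\Sigma_i\coloneqq\sum_{y\in U_i}G(y)\xi(y)$. Define
\[
E_1\coloneqq\{\Sigma_1\geq-K^{-1}\log R\},\qquad E_i\coloneqq\{\Sigma_i\geq\gamma K^{-1}\log R\}\quad(2\leq i\leq K)\,.
\]
Then $\P(E_1)\to1$. For $i\geq2$ the coefficients of $\Sigma_i$ tend to zero, so the G\"artner--Ellis theorem gives $\P(E_i)=R^{-\gamma^2/(2K)+o(1)}$. The intersection $H\coloneqq\bigcap_{i=0}^KE_i$ therefore has probability $p\geq R^{-2}$ for large $R$. With $j\coloneqq\lceil R^2\rceil$, on $H$ we have
\begin{equation}\label{eq:peak}
\sum_{|y|<R}G(y)\xi(y)\geq(a-C/K)\log j\,.
\end{equation}
In this proof, the constant in $C/K$ does not depend on $K$.

Let $x\in U_i$, with the convention $i=K+1$ for $|x|\geq R$. Consider the events $E_0(0)$ and $E_0(x)$, the events $E_l(0)$ with $l\geq1$ and $|l-i|\geq2$, and the events $E_l(x)$ with $1\leq l\leq i-2$. They depend on disjoint sets of sites. Since $\gamma<2$,
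\[
\P(H(0)\cap H(x))\leq pR^{C/K}R^{\gamma^2/2-2}(|x|\wedge R)^{-\gamma^2/2}\leq pR^{C/K}(|x|\wedge R)^{-2}\,.
\]
Average over the walk and the scenery. The number of times $k<j$ at which $H(X_k)$ occurs has mean $jp$ and second moment at most $CjpR^{C/K}\log R$. The first such time $\tau$ is thus smaller than $j$ with probability at least $R^{-C/K}$.

\step3 Fix $\delta>0$. Let $j\leq k\leq2j$ and $t\leq j^{1+\eps}$. The coordinate Lipschitz constants of $P^ku_t(0)$, and those of $V_k(0)+\sum_{|y|<R}G(y)\xi(y)$, are at most $C/j$. Their squares sum to at most $C(1+\eps\log j)$. For small $\eps$, \eqref{eq:conc} shows that both variables are within $\delta\log j$ of their means, except with probability $j^{-2}$. A union bound makes this true at $X_{2j-k}$ for all such $k$, except with probability $O(1/j)$. Choose $K$ so large that $C/K<\min\{\delta,\eps\}$.

Consider the strategy of walking until time $2j$ and then playing optimally for $t$ steps. Improve it by stopping at $\tau<j$ whenever that is better. This gives
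\[
u_{t+2j}\geq V_{2j}+P^{2j}u_t+\mathbf E_0\bigl[(-V_{2j-\tau}-P^{2j-\tau}u_t)_+(X_\tau);\ \tau<j\bigr]\,.
\]
If $\E u_t\leq(a-4\delta)\log j$, then \eqref{eq:peak} and Step~2 yield $\E u_{t+2j}-\E u_t\geq\frac12\delta j^{-\eps/2}\log j$. These two inequalities cannot both hold for all multiples $t$ of $2j$ up to $j^{1+\eps}$. Hence
\[
\E u_{\lfloor j^{1+\eps}\rfloor}\geq(a-4\delta)\log j
\]
for all large $R$ in the sequence. Letting $\eps$ and $\delta$ tend to zero proves the lower bound. When every sequence is allowed, monotonicity of $\E u_t$ gives the full limit.
\end{proof}

\end{document}
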